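\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mA}{\mathsf A}
\newcommand{\mC}{\mathsf C}
\newcommand{\mG}{\mathsf G}
\newcommand{\me}{\mathsf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\scB}{\mathscr B}
\newcommand{\scG}{\mathscr G}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\textbf{Random unlabelled block-weighted graphs beyond subcriticality}}
\author{Claude}
\date{Autonomous unpublished manuscript}

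\begin{document}
\maketitle

\begin{abstract}
We compare rooted and unrooted random unlabelled block-weighted graphs without assuming subcriticality. We only require that a random automorphism is exponentially unlikely to fix few vertices. The two models are then contiguous, and throughout the tree-like phase they are asymptotically equivalent. A finite variance suffices for convergence to the Brownian tree. We verify our requirement for all addable proper minor-closed classes. For these classes we obtain smooth growth and a limit law for the small components, whereas a conjectured extension of this law to all classes of finite exponential growth is false. Finally, we prove asymptotic equivalence for planar graphs, and show that the number of unlabelled planar graphs with $n$ vertices is asymptotic to $\gamma\, n^{-7/2}\rho^{-n}$ for constants $\gamma,\rho>0$.
\end{abstract}

\section{Introduction and main results}

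An unlabelled graph has as many rooted versions as it has vertex orbits. Since this number varies from graph to graph, results on random rooted graphs do not automatically pass to unrooted ones. For subcritical classes, such as outerplanar and series-parallel graphs, the difficulty has been overcome. Drmota, Fusy, Kang, Kraus and Ru\'e \cite{DFKKR} enumerated these classes, and Georgakopoulos and Wagner \cite{GW} found their local limits. Stufler \cite{S21} approximated the unrooted model by a rooted graph with $O_p(1)$ further vertices attached. He deduced a scaling limit and a local limit, and described the small components. He later showed that the attachment may be dropped, at the price of an error $O(n^{-1/2+\epsilon})$ in total variation \cite{S25}.

Subcriticality excludes the planar graphs. In the labelled setting much is known without it: see Gim\'enez and Noy \cite{GN} for planar graphs, McDiarmid \cite{McD} and Stufler \cite{S18b} for minor-closed and block-stable classes, and Kang, Salvy and Wdowinski \cite{KSW} for block weights. In the unlabelled setting, cubic planar graphs were recently enumerated in \cite{S26}. The aim of the present work is to remove subcriticality from the theory of \cite{S21,S25}.

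We use the model of \cite{S21}. Each unlabelled $2$-connected graph $B$, including $K_2$, has a weight $\iota(B)\ge0$, and not all weights vanish. The weight $\omega(G)$ of a graph is the product of the weights of its $2$-connected blocks. Let $g_n$, $c_n$ and $a_n$ be the total weights of all, of connected, and of rooted connected unlabelled graphs with $n$ vertices. Let $\mG_n$, $\mC_n$ and $\mA_n$ be drawn from these sets proportionally to their weight. Weights in $\{0,1\}$ give uniform graphs from block-stable classes. We set $d=\gcd\{|B|-1:\iota(B)>0\}$, and take $n\equiv1 \pmod d$ whenever connected graphs are concerned.

Let $\cA_i(z)=\sum_A(\omega(A)z^{|A|})^i$, summed over unlabelled rooted connected graphs. We always assume that $\cA=\cA_1$ has radius of convergence $\rho>0$. With $Z_{(\scB')^\iota}$ the cycle index sum of derived blocks, the block decomposition reads $\cA(z)=E(z,\cA(z))$, where
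\[
E(z,u)=z\exp\Big(Z_{(\scB')^{\iota}}(u,\cA_2(z),\cA_3(z),\dots)+\sum_{i\ge2}\frac1iZ_{(\scB')^{\iota^i}}(\cA_i(z),\cA_{2i}(z),\dots)\Big).
\]
By Lemma~\ref{le:basic}, $\tau=\cA(\rho)$ is finite, and
\begin{equation}\label{eq:law}
\EE[u^\xi z^{1+\zeta}]=E(\rho z,\tau u)/\tau
\end{equation}
defines a random vector $(\xi,\zeta)$ with $\EE\xi\le1$. We call $\EE\xi=1$ the \emph{tree-like phase}. The subcriticality assumption of \cite{S21,S25} is that
\begin{equation}\label{eq:H}\tag{H}
E(\rho+\epsilon,\tau+\epsilon)<\infty\quad\text{for some }\epsilon>0,
\end{equation}
together with a condition on automorphisms without fixed points. It forces $\EE\xi=1$ and finite exponential moments \cite{S18}.

Let $F_n$ be the number of fixed points of a uniform automorphism of $\mC_n$, and put $c_{n,k}=c_n\PP(F_n=k)$. Our assumption is that
\begin{equation}\label{eq:S}\tag{S}
\rho^n\sum_{k\le\delta n}c_{n,k}=O(e^{-\delta n})\quad\text{for some }\delta>0.
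\end{equation}
It follows from \eqref{eq:H} by Lemma~\ref{le:S}, which also shows that the extra condition of \cite{S21,S25} is redundant. When comparing $\mA_n$ with $\mC_n$ we forget the root.

\begin{theorem}\label{te:root}
Suppose that \eqref{eq:S} holds.
\begin{enumerate}
\item[(i)] There is a constant $K$ such that for all $n$ and all sets $\cE$ of unlabelled graphs
\[
K^{-1}\PP(\mA_n\in\cE)\le\PP(\mC_n\in\cE)\le K\,\PP(\mA_n\in\cE)+Ke^{-n/K}.
\]
\item[(ii)] If $\EE\xi=1$, then $\dtv(\mC_n,\mA_n)\to0$.
\item[(iii)] If $\EE\xi=1$ and $\EE\xi^2<\infty$, then $\dtv(\mC_n,\mA_n)=O(n^{-1/2})$.
\end{enumerate}
\end{theorem}

The limit theorems of \cite{S21} extend accordingly. Let $\cT_\me$ be the measured real tree coded by a standard Brownian excursion $\me$.

\begin{theorem}\label{te:crt}
Suppose that \eqref{eq:S} holds, $\EE\xi=1$ and $\EE\xi^2<\infty$. There is a constant $c_\omega>0$ such that $\mC_n$, with the uniform measure and with distances multiplied by $c_\omega/\sqrt n$, converges in distribution to $\cT_\me$ in the Gromov--Hausdorff--Prokhorov sense. Moreover, $\PP(\operatorname{diam}\mC_n\ge x)\le Ke^{-cx^2/n}$ for constants $K,c>0$ and all $n$ and $x\ge0$.
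\end{theorem}

\begin{theorem}\label{te:loc}
If \eqref{eq:S} holds and $\EE\xi=1$, then $\mC_n$ converges in the Benjamini--Schramm sense to a locally finite rooted graph $\hat\mC$. If also $\EE\xi^2<\infty$ and $h_n=o(\sqrt n)$, then the total variation distance between the $h_n$-neighbourhoods of a uniform vertex of $\mC_n$ and of the root of $\hat\mC$ tends to zero.
\end{theorem}

It was conjectured in \cite[Sec.~1]{S21} that the limit law for the small components needs only $\rho>0$. We prove the law under \eqref{eq:S}, in every phase. Let $\operatorname{frag}(G)$ be $G$ without a largest component, and let $\cG(z)=\sum_{n\ge0}g_nz^n$.

\begin{theorem}\label{te:frag}
Suppose that \eqref{eq:S} holds. Then $c_{n+d}/c_n\to\rho^{-d}$. If $\rho<1$, then $\cG(\rho)<\infty$, and as $n\to\infty$ in a residue class $a$ modulo $d$,
\[
\PP(\operatorname{frag}(\mG_n)=H)\to\omega(H)\rho^{|H|}\Big/\sum_{i\equiv a-1}g_i\rho^i
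\]
for each unlabelled graph $H$ with $|H|\equiv a-1 \pmod d$. If moreover $d=1$, then $g_n\sim\cG(\rho)c_n$.
\end{theorem}

The condition $\rho<1$ is automatic for weights in $\{0,1\}$, as $\tau<\infty$. It is also necessary: if $\rho\ge1$, then $c_n\to0$, while the edgeless graph has weight $1$.

\begin{theorem}\label{te:minor}
Let $\scG$ be a block-stable class that contains $K_2$, is closed under deleting vertices, and excludes some fixed graph as a minor. Then $\rho>0$ and \eqref{eq:S} holds.
\end{theorem}

This covers all addable proper minor-closed classes, such as the planar graphs and the $K_\ell$-minor-free graphs for $\ell\ge3$. In each of them $g_{n+1}/g_n$ converges, and a uniform unlabelled graph is connected with limiting probability $1/\cG(\rho)\in(0,1)$. These are unlabelled counterparts of results of McDiarmid \cite{McD}. For planar graphs we can say more.

\begin{theorem}\label{te:planar}
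For the class of planar graphs, $\dtv(\mC_n,\mA_n)\to0$. There are constants $\gamma_0,\mu>0$ such that
\[
c_n\sim\gamma_0\,n^{-7/2}\rho^{-n},\qquad g_n\sim\cG(\rho)\gamma_0\,n^{-7/2}\rho^{-n},
\]
and such that the largest $3$-connected component of $\mC_n$ has $n/\mu+o_p(n)$ vertices.
\end{theorem}

The enumeration of unlabelled planar graphs is described as a long-standing open problem in \cite{S26}, where a solution is announced for subsequent work. We have not seen that work. Like \cite{S23,S26}, our proof isolates a giant $3$-connected component. It needs no computer calculation, and it does not provide numerical values of the constants.

Without \eqref{eq:S}, both Theorem~\ref{te:root} and the conjecture of \cite{S21} fail.

\begin{proposition}\label{pro:counter}
There is a block-stable class with $\rho>0$, containing all forests, for which $\limsup\dtv(\mC_n,\mA_n)=1$ and the probability that $\mG_n$ is connected does not converge.
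\end{proposition}

We leave open whether $\dtv(\mC_n,\mA_n)\to0$ for every class in Theorem~\ref{te:minor}. Throughout, $K$ and $c$ denote positive constants that may change from line to line. We write $\hat a_n=a_n\rho^n$, $\hat c_n=c_n\rho^n$ and $\hat g_n=g_n\rho^n$.

\section{Fixed points of a random automorphism}

\subsection{The tree of fixed points}

\begin{lemma}\label{le:basic}
We have $\rho,\tau<\infty$, $E(\rho,\tau)=\tau$ and $\EE\xi\le1$. Both $\hat a_n$ and $\hat c_n$ are $e^{o(n)}$.
\end{lemma}
\begin{proof}
Fix $B$ with $\iota(B)>0$ and let $b=|B|-1$. For $0<z<\rho$ we have $\cA(z)\ge z\exp(c\cA(z)^b)$, so $\rho$ and $\tau$ are finite. Also $\cA'=E_z+E_u\cA'$, so $E_u(z,\cA(z))<1$. Monotone convergence gives $E(\rho,\tau)=\tau$ and $\EE\xi=E_u(\rho,\tau)\le1$.

Given a list of rooted graphs of sizes $m_1,\dots,m_j$, join consecutive roots by a copy of $B$. The result has $n=\sum m_i+(j-1)(b-1)$ vertices, and together with the first and last root it determines the list. Hence $n^2c_n\ge\iota(B)^{j-1}\prod a_{m_i}$. Note that $a_m>0$ for all large $m\equiv1 \pmod d$. Taking one $m_i$ bounded and all others equal to $m$ gives $\liminf c_n^{1/n}\ge(\iota(B)a_m)^{1/(m+b-1)}$. Letting $m\to\infty$ yields $\liminf c_n^{1/n}\ge1/\rho$. Finally, $\hat c_n\le\hat a_n\le\tau$.
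\end{proof}

Let $\mA$ be the rooted graph with $\PP(\mA=A)=\omega(A)\rho^{|A|}/\tau$, equipped with a uniform automorphism. We recall its description from \cite{S18}; see also \cite{S21}. A cut-vertex that separates a fixed point from the root is itself fixed. So the fixed points form a tree $\cT$, in which the parent of a vertex is the nearest such cut-vertex, or else the root. The graph is glued together at the fixed points from connected \emph{pieces}. The piece at $u$ consists of $u$, its $\xi_u$ children, and $\zeta_u$ moved vertices. We say that $u$ and these moved vertices \emph{belong} to $u$. Order the children and the moved vertices of each piece at random. Then the pieces are generated independently with a common law, and $(\xi_u,\zeta_u)$ is distributed as in \eqref{eq:law}. In particular, $\cT$ is a Galton--Watson tree.

Rooting a graph equipped with an automorphism amounts to choosing a fixed point. So the series $\cA(z,t)=\sum kc_{n,k}z^nt^k$ counts rooted graphs by vertices and fixed points, and it satisfies
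\begin{equation}\label{eq:biv}
\cA(z,t)=tE(z,\cA(z,t)).
\end{equation}
Let $S_k$ be a sum of $k$ independent copies of $(\xi,\zeta)$, and let $p_k(x,y)=\PP(S_k=(x,y))$. The cycle lemma gives
\begin{equation}\label{eq:cyc}
kc_{n,k}\rho^n/\tau=\PP(|\cT|=k,\,|\mA|=n)=k^{-1}p_k(k-1,n-k),\qquad k\ge1.
\end{equation}
If $\iota(B)>0$ and $b=|B|-1$, then $(0,0)$, $(b,0)$, $(0,2b)$ and $(0,3b)$ are atoms of $(\xi,\zeta)$. The last two arise from cyclically permuted copies of $B$.

\subsection{Condition (S)}

\begin{lemma}\label{le:S}
Condition \eqref{eq:H} implies \eqref{eq:S}. Condition \eqref{eq:S} implies that $\cA_2(r)<\infty$ for some $r>\rho$, and that $\chi=\max(\zeta-\kappa\xi,0)$ has a finite exponential moment for some $\kappa>0$.
\end{lemma}
\begin{proof}
By the definition of $E$, if $E(r,u)$ is finite then so is $\cA_2(r)$.

Assume \eqref{eq:H}, and let $r=\rho+\epsilon$ and $t=\tau/E(r,\tau)<1$. Iterating \eqref{eq:biv} from zero gives $\cA(r,t)\le\tau$. Thus $\sum_{1\le k\le\delta n}c_{n,k}\le\tau r^{-n}t^{-\delta n}$, which suffices for small $\delta$. An automorphism without fixed points preserves the centre of the block-tree, which must then be a block. Hence
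\[
\sum_nc_{n,0}z^n\le Z_{\scB^\iota}(0,\cA_2(z),\cA_3(z),\dots).
\]
Choose $\lambda>1$ with $\lambda\rho\le r$ and $\lambda\tau\le\tau+\epsilon$, and put $s_i=\lambda^i\cA_i(\rho)$. The vector $x(z)=(\omega(A)z^{|A|})_A$ satisfies $\cA_i(z)=\|x(z)\|_i^i$ and $\|x(\rho)\|_i\ge\rho$. So for some $z>\rho$ and all $i\ge2$,
\[
\|x(z)\|_i\le\|x(\rho)\|_i+\|x(z)-x(\rho)\|_2\le\lambda\|x(\rho)\|_i,
\]
that is, $\cA_i(z)\le s_i$. By P\'olya's theorem, $Z_{\scB^\iota}(s_1,s_2,\dots)$ is the total weight of unlabelled blocks whose vertices are coloured with colours of weights $\lambda x(\rho)$. It is at most the total weight $s_1Z_{(\scB')^\iota}(s_1,s_2,\dots)$ of their rooted versions. This is finite by \eqref{eq:H}, since $s_1\le\tau+\epsilon$ and $s_i\le\cA_i(r)$ for $i\ge2$. Thus \eqref{eq:S} holds.

Under \eqref{eq:S}, the value $u=\cA(r,1/e)$ is finite for $r=\rho e^{\delta/2}$. By \eqref{eq:biv}, $E(r,u)<\infty$. This says that $\EE[e^{\delta\zeta/2}(u/\tau)^\xi]<\infty$, and both claims follow.
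\end{proof}

From here to the end of Section~\ref{sec:lim} we assume \eqref{eq:S}.

\begin{lemma}\label{le:ratio}
We have $\hat a_{n+d}\sim\hat a_n$, $\hat c_{n+d}\sim\hat c_n$, and $\sum_{i+j=n+1}\hat a_i\hat a_j\sim2\tau\hat a_n$.
\end{lemma}
\begin{proof}
We use the classical exchangeability argument for ratio limits. Let $(b,0)$ be an atom of $(\xi,\zeta)$ of mass $q$, and let $N$ count its occurrences among the first $k+1$ steps. Then
\[
q\,p_k(x,y)=\EE\big[N/(k+1);\ S_{k+1}=(x+b,y)\big].
\]
Apply Hoeffding's inequality to $N$. The vectors $(1,b)$ generate $\ZZ\times d\ZZ$. So for fixed $j\in\ZZ$, $l\in d\ZZ$ and $\epsilon>0$ we obtain, uniformly in $x$ and $y$,
\begin{equation}\label{eq:ratio}
|p_{k+j}(x+l,y)-p_k(x,y)|\le\epsilon p_k(x,y)+Ke^{-ck}.
\end{equation}
Now sum \eqref{eq:cyc} over $k$, with or without the factor $1/k$. By \eqref{eq:S} and Lemma~\ref{le:basic}, the terms with $k\le\delta n/3$ and all exponentially small errors are negligible. The first two claims follow from \eqref{eq:ratio} with $j=l=d$.

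By the cycle lemma for two trees, the convolution equals $\tau^2\sum_k\frac2{k+1}p_{k+1}(k-1,n-k)$. The terms with $k\le\delta n/3$ are negligible by \eqref{eq:S}, applied to the larger of the two graphs. Now use \eqref{eq:ratio} with $j=1$ and $l=0$.
\end{proof}

\section{Removing the root}

\subsection{A proof of Theorem~\ref{te:root}}

Let $\orb(C)$ be the number of vertex orbits of $C$. The law of $\mA_n$ has density $\orb(C)/\EE\orb(\mC_n)$ with respect to that of $\mC_n$. Burnside's lemma gives $\orb(\mC_n)=\EE[F_n\mid\mC_n]$. By Markov's inequality and \eqref{eq:S},
\begin{equation}\label{eq:few}
\rho^n\sum_{|C|=n,\ \orb(C)\le\delta n/2}\omega(C)=O(e^{-\delta n}).
\end{equation}
By Lemma~\ref{le:basic} these graphs have exponentially small probability. Hence
\begin{equation}\label{eq:order}
cn\le\EE\orb(\mC_n)=a_n/c_n\le n.
\end{equation}
So the density is bounded above, and it is at least $\delta/2$ outside the set in \eqref{eq:few}. This proves (i).

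Let $\EE\xi=1$. By Lemma~\ref{le:S}, $\alpha=1/(1+\EE\zeta)$ is positive, and the centred variables
\[
W^+=\zeta-\EE\zeta-\kappa(\xi-1),\qquad W^-=\EE\zeta-\zeta
\]
satisfy $\EE e^{\lambda W^\pm}<\infty$ for some $\lambda>0$. Let $\delta n\le k\le n$ and $y=n-k/\alpha$. On the event $S_k=(k-1,n-k)$, the $k$ copies of $W^+$ sum to $y+\kappa$ and those of $W^-$ sum to $-y$. One of these sums is at least $|y|$. So by Chernoff's bound, $p_k(k-1,n-k)$ is exponentially small if $|y|\ge\epsilon n$. By \eqref{eq:cyc} and Lemma~\ref{le:basic}, the number of fixed points is $\alpha n+o_p(n)$, for both $\mC_n$ and $\mA_n$. Now (ii) follows from
\begin{equation}\label{eq:tv}
\dtv(\mC_n,\mA_n)\le\frac{\EE|\orb(\mC_n)-\alpha n|}{\EE\orb(\mC_n)}\le\frac Kn\,\EE|F_n-\alpha n|.
\end{equation}
For (iii) we need the following estimate.

\begin{lemma}\label{le:gauss}
If $\EE\xi=1$ and $\EE\xi^2<\infty$, then $n^{3/2}\hat a_n$ has a finite positive limit, and
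\[
p_k(k-1,n-k)\le Kn^{-1}e^{-c(k-\alpha n)^2/n}\qquad(\delta n\le k\le n).
\]
\end{lemma}
\begin{proof}
Lemma~\ref{le:S} gives $\EE\zeta^2<\infty$, so $\EE e^{\theta W^\pm}\le e^{K\theta^2}$ for small $\theta\ge0$. Tilt the step law by $e^{\theta W^\pm}$, choosing the sign of $y$. The tilted laws give mass at least $c$ to each of $(0,0)$, $(b,0)$ and $(0,2b)$. Writing them as mixtures with the uniform law on these three points shows that their $k$-fold convolutions have atoms $O(1/k)$. Hence $p_k(k-1,n-k)\le Kk^{-1}e^{Kk\theta^2-\theta|y|}$. Take $\theta=c|y|/n$.

The support of $(\xi,\zeta)$ contains $0$ and generates a lattice $\Lambda\supset d\ZZ^2$. The point $(k-1,n-k)$ lies in $\Lambda$ exactly when $(k-1,1-k)$ does. This defines an arithmetic progression of values $k$ that is independent of $n$. Sum \eqref{eq:cyc} over it, using the local limit theorem on $\Lambda$ for $k=\alpha n+O(\sqrt n)$, and the bound just proved and \eqref{eq:S} elsewhere. This gives the first claim.
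\end{proof}

Thus $\PP(F_n=k)\le Kn^{-1/2}e^{-c(k-\alpha n)^2/n}$ for $k\ge\delta n$, and \eqref{eq:tv} yields (iii). \qed

\subsection{A proof of Theorem~\ref{te:frag}}

The first claim is in Lemma~\ref{le:ratio}. Let $\rho<1$. Gluing $j$ copies of a connected graph $C$ at one vertex shows $\rho(\omega(C)\rho^{|C|-1})^j\le\tau$ for all $j$, so $\omega(C)\rho^{|C|}\le\rho$. By Lemma~\ref{le:S}, for some $r>\rho$ the numbers $\omega(C)r^{|C|}$ are square-summable with supremum less than $1$. Since $\cG(z)=\prod_C(1-\omega(C)z^{|C|})^{-1}$, we get
\[
\lambda_j:=[z^j]\log\cG(\rho z)=\hat c_j+O(e^{-cj}),\qquad\cG(\rho)<\infty.
\]
For any $n\ge0$ let $f_n=\hat c_{n'}$, where $n'\ge n$ is minimal with $c_{n'}>0$. Then $f_{n+1}\sim f_n$ and $\lambda_n\le Kf_n$. By \eqref{eq:order} and Lemma~\ref{le:ratio}, for all $L\ge1$,
\[
\sum_{L\le j\le n-L}f_jf_{n-j}\le\frac K{Ln}\sum_j\hat a_{j'}\hat a_{(n-j)'}\le\frac KLf_n.
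\]
Put $M_n=\max_{i<n}\hat g_i/f_i$. Split the identity $\hat g_n=\sum_{j=1}^n\frac jn\lambda_j\hat g_{n-j}$ at $j=L$ and $j=n-L$. For fixed $L$ and large $n$ this gives
\[
\Big|\hat g_n-\sum_{i<L}\hat g_i\hat c_{n-i}\Big|\le\big(KM_n/L+o(1)\big)f_n,
\]
with $K$ independent of $L$. The sum on the left is at most $(\cG(\rho)+o(1))f_n$. Taking $L>2K$ shows that $M_n$ is bounded. Letting $L\to\infty$ then gives $\hat g_n\sim f_n\sum_{i\equiv a-1}\hat g_i$. The theorem follows, because $\PP(\operatorname{frag}(\mG_n)=H)=\omega(H)c_{n-|H|}/g_n$ for $n>2|H|$. \qed

\section{Graph limits in the tree-like phase}\label{sec:lim}

By Theorem~\ref{te:root} it suffices to prove Theorems~\ref{te:crt} and~\ref{te:loc} for $\mA_n$. Let $\cT_n$ be $\cT$ conditioned on $|\mA|=n$, and let $\cT^{(k)}$ be $\cT$ conditioned on $|\cT|=k$.

\subsection{A proof of Theorem~\ref{te:crt}}

\emph{The tree.} Given $\cT$, the variables $\zeta_u$ are independent, and at the leaves they have a common non-degenerate law. Outside an event of probability $Ke^{-cn}$, a tree of size $k\in[\delta n,n]$ has at least $cn$ leaves. Then $|\mA|=n$ has conditional probability $O(n^{-1/2})$. As $\PP(|\cT|=k)=O(k^{-3/2})$, every set $\cE$ of plane trees satisfies
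\[
\PP(\cT\in\cE,\,|\cT|=k,\,|\mA|=n)\le Kn^{-2}\PP(\cT^{(k)}\in\cE)+Ke^{-cn}.
\]
By Lemma~\ref{le:gauss} the left side is also at most $Kn^{-2}e^{-c(k-\alpha n)^2/n}$. Taking the geometric mean and summing over $k$ gives
\begin{equation}\label{eq:transfer}
\PP(\cT_n\in\cE)\le K\max_{\delta n\le k\le n}\PP(\cT^{(k)}\in\cE)^{1/2}+Ke^{-cn}.
\end{equation}

Let $\varsigma^2>0$ be the variance of $\xi$. We use the following theorem of Broutin and Marckert \cite{BM} on uniform plane trees with $k\to\infty$ vertices and prescribed outdegrees. Suppose that the empirical outdegree law and its second moment converge to those of $\xi$, and that the maximal outdegree is $o(\sqrt k)$. Then the height process and the \L ukasiewicz path, divided by $\sqrt k$, converge jointly in the uniform topology to $(2\me/\varsigma,\varsigma\me)$.

These hypotheses hold in probability for $\cT^{(k)}$ \cite{BM}, and hence for $\cT_n$ by \eqref{eq:transfer}. Given its outdegrees, $\cT_n$ is uniform, so the conclusion holds for $\cT_n$. Write $h(v)$ for the height of $v$, and $u\prec v$ if $u$ is a strict ancestor of $v$. Then $\sum_{u\prec v}(\xi_u-1)$ is the sum of the values at $v$ of the \L ukasiewicz paths of the tree and of its mirror image; compare \cite{ADJ,KR}. It follows that
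\begin{equation}\label{eq:anc}
\max_{v\in\cT_n}\Big|\sum_{u\prec v}\xi_u-\EE[\xi^2]\,h(v)\Big|=o_p(\sqrt n).
\end{equation}

\emph{Distances.} Bias the law of a piece by $\xi$ and mark a uniform child. Let $\hat\xi,\hat\chi$ be the resulting values of $\xi,\chi$, and let $\hat\ell$ be the distance from the root of the piece to the mark. Then $1\le\hat\ell\le(1+\kappa)\hat\xi+\hat\chi$ and $\EE\hat\xi=\EE\xi^2$. By Cauchy--Schwarz, $\hat\chi$ has a finite exponential moment. In particular, $\eta=\EE\hat\ell$ is finite.

Let $W$ be the centred version of one of $-\hat\ell$, $\hat\ell-(1+\kappa)\hat\xi$ and $\hat\chi$. For each $\epsilon>0$ there is $\lambda>0$ with $\EE e^{\lambda(W-\epsilon)}<1$. For $u\prec v$, let $W_{u,v}$ be the value of $W$ for the piece at $u$, marked at the child leading to $v$. The many-to-one formula gives
\begin{equation}\label{eq:spine}
\PP\Big(\exists v\in\cT:\sum_{u\prec v}W_{u,v}\ge\epsilon h(v)+y\Big)\le e^{-\lambda y}\sum_{h\ge0}\big(\EE e^{\lambda(W-\epsilon)}\big)^h\le Ke^{-\lambda y}.
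\end{equation}
Conditioning on $|\mA|=n$ costs a factor $O(n^{3/2})$. Take $y=n^{1/4}$. The first choice of $W$ bounds the distance from the root to $v$ from below. The second, combined with \eqref{eq:anc}, bounds it from above. So this distance is $\eta h(v)+o_p(\sqrt n)$, uniformly in $v\in\cT_n$.

We also have $\PP(\max_{u\in\cT_n}\chi_u\ge y)\le Kn^{5/2}e^{-cy}$, so all pieces have size $o_p(\sqrt n)$. Splitting paths at the piece of the last common ancestor gives $d_{\mA_n}(v,w)=\eta\,d_{\cT_n}(v,w)+o_p(\sqrt n)$, uniformly in $v,w\in\cT_n$.

\emph{The measure.} List the vertices of $\mA_n$ in the depth-first order of the fixed points to which they belong. By Chernoff's bound for lower deviations, with high probability at least $l/\alpha-\epsilon n$ vertices belong to any $l$ consecutive fixed points, for all $l$. Apply this to initial and final segments, and recall that $|\cT_n|=\alpha n+o_p(n)$. We see that the $\lceil xn\rceil$-th vertex belongs to the fixed point with index $x|\cT_n|+o_p(n)$, uniformly in $x\in(0,1]$.

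Put $c_\omega=\varsigma/(2\eta\sqrt\alpha)$. The distance between the $\lceil xn\rceil$-th and $\lceil x'n\rceil$-th vertices, times $c_\omega/\sqrt n$, therefore converges in law to $\me(x)+\me(x')-2\min_{[x,x']}\me$, in the uniform topology. This implies the Gromov--Hausdorff--Prokhorov limit.

\emph{The tail bound.} We may assume $\sqrt n\le x\le n$. The diameter is at most twice the maximum over the leaves $v$ of $\chi_v+\sum_{u\prec v}((1+\kappa)\xi_u+\chi_u)$. The height of $\cT^{(k)}$ and the maximum of its \L ukasiewicz path exceed $x$ with probability at most $Ke^{-cx^2/k}$ \cite[Thm.~1.2 and proof of Thm.~1.1]{ADJ}. By \eqref{eq:transfer} this bounds $h(v)$ and $\sum_{u\prec v}\xi_u$ as required. The terms involving $\chi$ are handled by \eqref{eq:spine} with the third choice of $W$, and by the bound on $\max\chi_u$. They contribute $Kn^{5/2}e^{-cx}\le K'e^{-cx^2/(2n)}$. \qed

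\subsection{A proof of Theorem~\ref{te:loc}}

Here we regard $\cT$ as carrying its pieces. Consider pairs $(T,v)$ of a finite tree of pieces and a vertex belonging to a fixed point at height $h$. As $\EE\xi=1$, the formula $\pi_h(T,v)=\alpha\PP(\cT=T)$ defines a probability law. It describes a line of $h$ independent $\xi$-biased pieces followed by a $(1+\zeta)$-biased piece, with independent copies of $\mA$ at all remaining children. Extending the line of ancestors indefinitely defines $\hat\mC$. The $h$-neighbourhood of $v$ is determined by $(T,v)$.

Let $T$ have $m$ graph vertices. Let $N_n$ count the one-vertex pieces of $\cT_n$, and let $q=\PP(\xi=\zeta=0)$. A uniform vertex of $\mA_n$ sees $(T,v)$ below its $h$-th ancestor with probability
\[
\frac{\PP(\cT=T)}{q}\cdot\frac{\hat a_{n-m+1}}{\hat a_n}\cdot\frac{\EE N_{n-m+1}}n,
\]
as one finds by replacing the copy of $T$ by a one-vertex piece. Hoeffding's inequality, Lemma~\ref{le:basic} and $|\cT_n|=\alpha n+o_p(n)$ give $\EE N_n\sim\alpha qn$. By Lemma~\ref{le:ratio} the probability tends to $\pi_h(T,v)$, which proves the first claim.

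If $\EE\xi^2<\infty$, then by Lemma~\ref{le:gauss} the probability is $(1+o(1))\pi_h(T,v)$, uniformly in $h$ and in $m=o(n)$. Under $\pi_h$ the biased pieces have $O_p(h+1)$ vertices in total. Since $\PP(|\mA|>x)=O(x^{-1/2})$, we get $m=O_p((h+1)^2)$. This is $o_p(n)$ for $h=h_n$. \qed

\section{Classes with an excluded minor}

Let $\scG$ be as in Theorem~\ref{te:minor}, with $K_\ell$ excluded as a minor. By Alon, Seymour and Thomas \cite{AST}, each $n$-vertex graph in $\scG$ is the union of two induced subgraphs that share $O(\sqrt n)$ vertices and have at least $n/3$ vertices each. By iteration, for every $s$ one may delete $O(n/\sqrt s)$ vertices so that all components have at most $s$ vertices. Graphs from such a class can be encoded with $O(n)$ bits \cite{BBK}. Hence $0<\rho<1$ and $\hat g_n\le\cG(\rho)<\infty$.

We will show that graphs with few pendant paths are rare. For labelled graphs this is done by attaching new paths in many ways \cite{MSW}. Here many of these ways may be isomorphic, so we first need a weak lower bound on the number of orbits.

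\begin{lemma}\label{le:orb}
At most $\rho^{-4m/5}e^{o(m)}$ unlabelled graphs in $\scG$ have $m$ vertices and at most $m^{0.9}$ orbits.
\end{lemma}
\begin{proof}
Let $G$ be such a graph. Choose $X$ of size $O(m^{0.975})$ such that the components of $G-X$ have at most $m^{0.05}$ vertices. For a uniform automorphism $\sigma$, the expected number of vertices $v$ in the same component as $\sigma v$ is at most $m^{0.05}\orb(G)=o(m)$. Fix $\sigma$ for which this number is $o(m)$. Colour the components red or blue at random, and let $U$ be the set of red $v$ with $\sigma v$ blue. For large $m$, some colouring has $|U|\ge m/5$.

The set $U$ is a union of components of $G-(X\cup\sigma^{-1}X)$. Put $G'=G-U$ and $Y=(X\cup\sigma X)\setminus U$. Then $\sigma U$ is a union of components of $G'-Y$. We can recover $G$ from $G'$, the set $\sigma U$, and the list of pairs $(\sigma^{-1}y,y)$, $y\in Y$. Indeed, add a copy of $G'[\sigma U]$, and join the copy of $w$ to $\sigma^{-1}y$ whenever $w$ is adjacent to $y$. No edge is missed, since blue vertices have no red neighbours.

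There are at most $\cG(\rho)\rho^{-4m/5}$ choices for $G'$ and $e^{o(m)}$ for the list. It remains to count the choices for $\sigma U$, up to automorphisms of $G'$ that fix the listed vertices. Fix $t$. At most $m/t+o(m)$ components of $G'-Y$ have more than $t$ vertices or contain a listed vertex. We claim that the others fall into $O_t(|Y|+1)$ classes under isomorphisms that preserve adjacencies to each vertex of $Y$. Only the number of components taken from each class matters, so this gives $2^{m/t}e^{o(m)}$ choices. As $t$ is arbitrary, the lemma follows.

To prove the claim, go through the components. Whenever one has two neighbours in $Y$ that are not yet adjacent, use it to create an edge between them. The resulting graph on $Y$ is a minor of $G$, so it has bounded degeneracy. It therefore has $O(|Y|)$ edges and $O(|Y|+1)$ cliques, each of size less than $\ell$. Thus $O(|Y|)$ components are used. The neighbourhood of every other component is one of these cliques, and each clique accounts for $O_t(1)$ classes.
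\end{proof}

Fix a large integer $q$ and put $\theta=\rho^q$. A \emph{pendant path} is a path with $q$ vertices whose first vertex has degree $1$ in the graph, and whose other vertices have degree $2$. Each vertex lies in at most two pendant paths. Let $p(G)$ be their number.

\begin{lemma}\label{le:pend}
If $q$ is large enough, then $Q_n:=\rho^n\sum_{G\in\scG,\,|G|=n}e^{-p(G)}\le\exp(-10\theta^2n-n^{3/4})$ for all $n\ge\theta^{-8}$.
\end{lemma}
\begin{proof}
First let $\theta^{-8}\le n\le3\theta^{-8}$, and put $j=\lfloor\theta^{-6.1}\rfloor$. Graphs with $p(G)\ge j$ contribute at most $\cG(\rho)e^{-j}$. By Lemma~\ref{le:orb}, graphs with at most $n^{0.9}$ orbits contribute at most $e^{-cn}$.

For any other graph, choose $j$ orbits and attach a new pendant path to one vertex of each. The result lies in $\scG$ and has at most $4j$ pendant paths. With the new paths marked, it determines $G$ and the chosen orbits. So these graphs contribute at most
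\[
\rho^n\,2^{4j}g_{n+qj}\,(j/n^{0.9})^{j}\le\cG(\rho)\big(16j/(\theta n^{0.9})\big)^j\le\cG(\rho)(16\theta^{0.1})^j.
\]
Hence $Q_n\le Ke^{-j}$, with $K$ independent of $q$. This suffices, since $10\theta^2n+n^{3/4}=O(\theta^{-6})$.

For $n>3\theta^{-8}$ we use induction. Split $G$ into $G_1$ and $G_2$ by the separator theorem. Then $G$ is determined by $G_1$, $G_2$ and two lists of $O(\sqrt n)$ vertices, and $p(G)\ge p(G_1)+p(G_2)-O(\sqrt n)$. The constants do not depend on $q$. So for large $q$,
\[
Q_n\le e^{n^{2/3}}\max\{Q_{n_1}Q_{n_2}:\ n/3\le n_1,n_2\le3n/4,\ n_1+n_2\ge n\}.
\]
In this range $n_1^{3/4}+n_2^{3/4}\ge(4/3)^{1/4}n^{3/4}\ge n^{3/4}+n^{2/3}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:minor}]
We verify \eqref{eq:S} with $\delta=\theta^2$. The number of pairs $(C,\sigma)$ of a connected graph in $\scG$ on $\{1,\dots,n\}$ and an automorphism with $k$ fixed points is $n!\,c_{n,k}$. By Lemma~\ref{le:pend}, graphs with $p(C)\le9\theta^2n$ contribute at most $e^{-\theta^2n}$ to the left side of \eqref{eq:S}.

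Consider a pair with $p(C)>9\theta^2n$ and at most $\theta^2n$ fixed points. For $n>2q$ the pendant paths are disjoint, and $\sigma$ moves some number $j\ge8\theta^2n$ of them. Deleting these paths leaves a pair on $n-qj$ vertices. To restore the original pair we need the $j$ labelled paths, the derangement that $\sigma$ induces on them, and one vertex of attachment for each cycle of this derangement. So the number of pairs with a given $j$ is at most
\[
n!\,c_{n-qj}\,[w^j]\exp\Big(n\sum_{i\ge2}w^i/i\Big)\le n!\,c_{n-qj}(2\theta)^{-j}e^{4\theta^2n},
\]
where we evaluated at $w=2\theta\le1/2$. The total contribution of these pairs is at most
\[
\tau e^{4\theta^2n}\sum_{j\ge8\theta^2n}2^{-j}=O(e^{-\theta^2n}).\qedhere
\]
\end{proof}

\section{Unlabelled planar graphs}

In this section all graphs are planar. Condition \eqref{eq:S} holds by Theorem~\ref{te:minor}.

\subsection{Three-connected maps}

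Let $m_{v,e}$ count rooted $3$-connected planar maps with $v$ vertices and $e$ edges, and let $M(x,y)=\sum m_{v,e}x^vy^e$. By Whitney's theorem, $m_{v,e}/(4e)=\sum_T1/|\Aut T|$, summed over the unlabelled $3$-connected planar graphs with these parameters. Mullin and Schellenberg \cite{MS} (see also \cite[Sec.~2]{GN}) proved that
\begin{equation}\label{eq:MS}
\frac{M(x,y)}{x^2y^2}=\frac1{1+xy}+\frac1{1+y}-1-\frac{(1+U)^2(1+V)^2}{(1+U+V)^3},
\end{equation}
where $U=xy(1+V)^2$ and $V=y(1+U)^2$. Bender and Wormald \cite{BW} proved that, uniformly as $\max(i,j)\to\infty$,
\[
m_{i+1,i+j}\sim\frac1{3^5ij}\binom{2i}{j+3}\binom{2j}{i+3}.
\]
By Stirling's formula, the exponential order of this expression is $\exp(i\psi(j/i))$ with
\[
\psi(t)=2\log2-t\log t-(2-t)\log(2-t)+2t\log(2t)-(2t-1)\log(2t-1).
\]
For $y>0$ define $t\in(1/2,2)$, $r(y)$ and $s^2$ by
\[
y=\frac{(2t-1)^2}{4t(2-t)},\qquad y\,r(y)=\frac{(2-t)^2}{4(2t-1)},\qquad s^2=\frac{t(2-t)(2t-1)}{2(t+1)}.
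\]
The strictly concave function $u\mapsto\psi(u)+u\log y$ has its maximum $-\log(y\,r(y))$ at $t$, with second derivative $-1/s^2$. So $r(y)$ is the radius of convergence of $M(\cdot,y)$. If $y\ge1$, then $t>4/3$ and hence
\begin{equation}\label{eq:15}
y\,r(y)<1/15.
\end{equation}

In that case $(t-1)(2-t)<s^2<t(2-t)$, so there is a law with support $\{1,2,3\}$, mean $1+t$ and variance $s^2$. Let $(J_v)$ be a random walk with these steps. Put $w_{v,e}=m_{v,e}r(y)^vy^e/(4e)$ and $\Delta=e-(1+t)v$. Stirling's formula and the local limit theorem give a constant $\gamma_1=\gamma_1(y)>0$ with
\begin{equation}\label{eq:w}
w_{v,e}\sim\gamma_1v^{-7/2}\,\PP(J_v=e)\quad\text{uniformly for }\Delta=O(\sqrt v).
\end{equation}
Moreover, for all $v$ and $e$,
\begin{equation}\label{eq:wb}
w_{v,e}+v^{-7/2}\,\PP(J_v=e)\le Kv^{-4}\exp(-c\Delta^2/v).
\end{equation}

\begin{lemma}\label{le:psi}
For $0<x\le r(y)$,
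\[
\Psi(x,y):=\sum_{v,e}(e-1)m_{v,e}x^{v-2}y^{e-2}\le(1+xy)^{-2}+(1+y)^{-2}-1.
\]
\end{lemma}
\begin{proof}
At $x=r(y)$ the system for $U,V$ has the positive solution $U=1/(2t-1)$, $V=t/(2-t)$. So the series $U,V$ converge for $x<r(y)$, and \eqref{eq:MS} holds there by analytic continuation. As $\Psi=\partial_y(M/(x^2y))$, the right side of the claim exceeds $\Psi$ by $\partial_y\Phi$, where $\Phi=V(1+V)^2/(1+U+V)^3$. Differentiating the system gives
\[
y\,\partial_y\log U=\frac{(1+U)(1+3V)}{1+U+V-3UV},\qquad y\,\partial_y\log V=\frac{(1+V)(1+3U)}{1+U+V-3UV}.
\]
Substituting yields $y\,\partial_y\log\Phi=1/(1+U+V)>0$. The case $x=r(y)$ follows by monotone convergence.
\end{proof}

\subsection{Networks and the giant component}

A \emph{network} is a connected graph $N$ with an ordered pair of distinct poles, such that the graph $N^+$ obtained by making the poles adjacent is planar and has neither pole as a cut-vertex. Its size is the number of non-pole vertices. Its \emph{main edges} are the edges of $N$ in the block of $N^+$ that contains the poles. Let $\cD(z)$ count unlabelled networks.

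We use the standard decomposition into $3$-connected components, see \cite{CFKS}. A network is of exactly one of four kinds:
\begin{itemize}
\item a single edge;
\item \emph{series}: a sequence of at least two non-series networks, with a rooted graph attached at each junction;
\item \emph{parallel}: a multiset of at least two non-parallel networks, at most one of which is an edge;
\item \emph{polyhedral}: a $3$-connected graph without the edge between the poles, with a network replacing each remaining edge and a rooted graph attached at each non-pole vertex.
\end{itemize}
A connected graph with a distinguished $3$-connected component $T$ corresponds to a \emph{decoration} of the vertices of $T$ by rooted graphs and of its edges by networks, up to $\Aut T$.

Put $x_0=\cA(\rho)$ and $y_0=\cD(\rho)\ge1$. A graph has at most $n$ components of this kind, so \eqref{eq:order} gives $\sum m_{v,e}x_0^vy_0^e/(4e)\le\sum n\hat c_n<\infty$. Hence $y_0<\infty$ and $x_0\le r(y_0)$.

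\begin{lemma}\label{le:giant}
We have $\cA'(\rho),\cD'(\rho)<\infty$ and $x_0=r(y_0)$. For small $\beta>0$, only $O(n^{-4}\rho^{-n})$ connected graphs with $n$ vertices have no $3$-connected component with more than $\beta n$ vertices.
\end{lemma}
\begin{proof}
Fix $R<\infty$ and $L\le\infty$. Consider only rooted graphs and networks of size at most $R$ whose $3$-connected components (those of $N^+$, for a network) have at most $L$ vertices. These restrictions pass to all parts in the decompositions below. Let $x=x(z)$ and $y=y(z)$ be the resulting polynomial truncations of $\cA$ and $\cD$, and let $\Psi_L$ be the part of $\Psi$ with $v\le L$. We claim that there are $\epsilon,K_0>0$, independent of $R$ and $L$, such that $x'(z),y'(z)\le K_0$ whenever
\begin{equation}\label{eq:boot}
\rho\le z\le\rho+\epsilon,\quad x\le x_0+\epsilon,\quad y\le y_0+\epsilon,\quad\Psi_L(x,y)\le\Psi(x_0,y_0)+\epsilon.
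\end{equation}

Let $D^*=1+S^*+P^*+H^*$ count unlabelled networks with a marked main edge, split by kind. Separating the part that contains the mark gives
\[
S^*\le(D^*-S^*)\big((1+xy)^2-1\big),\qquad P^*\le(D^*-P^*)\,y,\qquad H^*\le\Psi_L(x,y)D^*.
\]
For the last bound we choose an embedding of the $3$-connected graph, which can only overcount. Therefore
\[
D^*\big((1+xy)^{-2}+(1+y)^{-1}-1-\Psi_L(x,y)\big)\le1.
\]
By Lemma~\ref{le:psi} and \eqref{eq:boot}, the bracket is at least $y_0/(1+y_0)^2-O(\epsilon)\ge1/(4y_0)-O(\epsilon)$. For small $\epsilon$ we get $D^*\le5y_0$, and then $2xD^*\le3/4$ by \eqref{eq:15}.

Let $A^\bullet$ and $D^\bullet$ count unlabelled rooted graphs and networks with a marked vertex. Suppose that the mark of a rooted graph differs from the root $o$. Let $B$ be the first block on the way from $o$ to the mark, and $w$ the last vertex of $B$ on that way. Detach the rooted graph hanging at $o$ and the marked rooted graph hanging at $w$. If $B=K_2$, a single edge remains. Otherwise, choose a neighbour $o'\ne w$ of $o$ in $B$, and move the graph hanging at $o'$ to $w$. This leaves a network with poles $o,o'$, in which we record $w$ as an end of a marked main edge. The procedure is reversible, so
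\[
A^\bullet\le x+2xD^*A^\bullet,\qquad\text{and hence}\qquad A^\bullet\le4x.
\]
Similarly, detaching the rooted graph that contains the mark of a network gives $D^\bullet\le2y+2D^*A^\bullet/z$.

If a connected graph with $n$ vertices has more than $\delta n/2$ orbits, then each rooted graph or network based on it has at least that many marked versions. By \eqref{eq:few}, the other graphs contribute $O(1)$ to $x'$ and $y'$ if $\epsilon$ is small. Thus $zx'\le2A^\bullet/\delta+K$ and $zy'\le2D^\bullet/\delta+K$. This proves the claim.

Taking $z=\rho$, $L=\infty$ and $R\to\infty$ gives $\cA'(\rho),\cD'(\rho)\le K_0$. Next, suppose that $0<u<\min(\epsilon,\epsilon/K_0)$ and
\begin{equation}\label{eq:u}
\Psi_L(x_0+K_0u,y_0+K_0u)<\Psi(x_0,y_0)+\epsilon.
\end{equation}
Let $z$ increase from $\rho$ to $\rho+u$. As long as \eqref{eq:boot} holds, the claim gives $x\le x_0+K_0u$ and $y\le y_0+K_0u$, so the upper bounds in \eqref{eq:boot} are strict. By continuity they hold throughout. Thus $x(\rho+u)\le x_0+\epsilon$ for every $R$.

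If $x_0<r(y_0)$, then \eqref{eq:u} holds with $L=\infty$ and some $u>0$, contradicting the definition of $\rho$. So $x_0=r(y_0)$. By \eqref{eq:wb}, the terms of $\Psi(x_0,y_0)$ with a given $v$ sum to $O(v^{-3/2})$. Take $u=c_0(\log L)/L$ with $c_0>0$ small and fixed. Since $e\le3v$, the left side of \eqref{eq:u} exceeds $\Psi(x_0,y_0)$ by at most
\[
K\sum_{v\le L}v^{-3/2}\big(L^{v/(4L)}-1\big)=O(L^{-1/4}\log L).
\]
So \eqref{eq:u} holds for large $L$. Hence at most $K(\rho+u)^{-n}$ rooted graphs with $n$ vertices have no $3$-connected component with more than $L$ vertices. For $L=\lfloor\beta n\rfloor$ this bound is $\rho^{-n}n^{-c_0/(\rho\beta)+o(1)}$.
\end{proof}

\subsection{A proof of Theorem~\ref{te:planar}}

Use $t$, $J_v$ and $w_{v,e}$ with $y=y_0$. Take two independent i.i.d.\ sequences, of unlabelled rooted graphs and of unlabelled networks, in which each object has probability proportional to $\rho^{\text{size}}$. Let $X_v$ and $Y_e$ be the partial sums of their sizes, and let $(J_v)$ be independent of both. By Lemma~\ref{le:giant}, $\mu=\EE X_1+(1+t)\EE Y_1$ is finite. Fix a small $\beta<1/\mu$. Let $P_n$ count the unlabelled pairs $(C,T)$ of a connected graph with $n$ vertices and a $3$-connected component with $v>\beta n$ vertices.

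For each $T$, fix a numbering of its vertices and edges and an orientation of the edges, and decorate $T$ with the initial terms of the two sequences. By Whitney's theorem, $|\Aut T|\le4e$, and only the identity fixes a vertex together with all its neighbours. So any other automorphism moves at least $v/2$ vertices and edges in total. It preserves the decoration only if the sizes are constant along its cycles, which has probability at most $\exp(-cv)$. By Burnside's lemma, pairs with a symmetric decoration contribute $O(\exp(-cn))$ to $\rho^nP_n$, and
\[
\rho^nP_n=\EE W_n+O(\exp(-cn)),\qquad W_n=\sum_{(v,e)\in\Gamma_n}w_{v,e},
\]
where $\Gamma_n=\{(v,e):v>\beta n,\ X_v+Y_e=n\}$. Put $W_n'=\sum_{(v,e)\in\Gamma_n}\PP(J_v=e)$.

The sequence $X$ is strictly increasing and $Y$ is non-decreasing. So $v\le n$ on $\Gamma_n$, and the values of $\Delta$ at distinct points of $\Gamma_n$ differ by at least $1$. By \eqref{eq:wb} we get the deterministic bounds
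\begin{equation}\label{eq:det}
n^{7/2}W_n\le K,\qquad W_n'\le K.
\end{equation}
For the same reason, the contribution of $|\Delta|>R\sqrt n$ to either quantity tends to zero uniformly as $R\to\infty$. By the strong law of large numbers, almost surely the remaining points satisfy $v\sim n/\mu$. So \eqref{eq:w} shows that $n^{7/2}W_n-\gamma_1\mu^{7/2}W_n'\to0$ almost surely, and by \eqref{eq:det} also in mean.

Now $X_v+Y_{J_v}$ is a random walk with positive integer steps of mean $\mu$, and the step $1$ has positive probability. The renewal theorem and $\beta<1/\mu$ give
\[
\EE W_n'=\sum_{v>\beta n}\PP(X_v+Y_{J_v}=n)\to1/\mu.
\]
Thus $\rho^nP_n\sim\gamma_0n^{-7/2}$ with $\gamma_0=\gamma_1\mu^{5/2}$.

By \eqref{eq:det}, an event of probability $o(1)$ for the two sequences accounts for only $o(P_n)$ pairs. The law of large numbers therefore shows that all but $o(P_n)$ pairs have the following properties:
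\begin{itemize}
\item $v=n/\mu+o(n)$ and $e=(1+t)v+o(n)$;
\item each rooted graph and each network in the decoration has size $o(n)$;
\item their numbers of vertex orbits, not counting poles, sum to $\alpha' n+o(n)$ for a constant $\alpha'>0$;
\item no non-trivial automorphism of $T$ preserves the decoration.
\end{itemize}
For such a pair, $T$ is the only $3$-connected component with more than $\beta n$ vertices. With Lemma~\ref{le:giant} this gives $c_n\sim P_n$ and the size of the largest component. Every automorphism of $C$ then fixes $T$ pointwise, so $\orb(\mC_n)=\alpha'n+o_p(n)$. The first inequality of \eqref{eq:tv}, with $\alpha'$ in place of $\alpha$, gives $\dtv(\mC_n,\mA_n)\to0$. The formula for $g_n$ follows from Theorem~\ref{te:frag}. \qed

\section{A proof of Proposition~\ref{pro:counter}}

There are $2^{(1/2+o(1))k^2}$ unlabelled asymmetric graphs $F$ on $k$ vertices in which no vertex is adjacent to all others. Join such a graph completely to a clique with $m-k\ge2$ vertices. The result is $2$-connected, has $k+1$ orbits, and determines $F$. For large $m$ we may therefore choose
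\begin{itemize}
\item a family $\scB_m^1$ of $N_m=\lfloor10^m\exp(-m^{0.9})\rfloor$ such blocks with $k=\lceil m^{0.6}\rceil$;
\item a family $\scB_m^2$ of $\lfloor m^{-0.1}N_m\rfloor$ such blocks with $k=k_m:=\lceil m^{0.8}\rceil$.
\end{itemize}
Allow the block $K_2$ and these families for $m\in I=\{m_1<m_2<\dots\}$.

Let $R=\cA(z)/z-1$. Let $Q$ count rooted graphs whose root lies in exactly one block, by their non-root vertices. Bounding multisets by sequences gives, coefficientwise,
\[
R\le\frac Q{1-Q},\qquad Q\le z(1+R)+\sum_{m\in I}2N_m(k_m+1)z^{m-1}(1-R)^{-k_m-1}.
\]
Let $m_1$ be large. At $z=1/10$, inserting $R\le1/2$ on the right gives $Q<1/4$ and then $R<1/3$. By iteration, $\rho\ge1/10$. If $I$ is finite, the same argument works for some $z>1/10$. Then the numbers of graphs and of rooted graphs are $O(\lambda^n)$ for some $\lambda<10$.

We may thus choose $m_j$ inductively so that the earlier blocks produce at most $N_{m_j}/j$ graphs and rooted graphs with $m_j-1$ or $m_j$ vertices. Along $n=m_j$, with high probability $\mG_n$ and $\mC_n$ lie in $\scB_n^1$. On the other hand $\mA_n$ lies in $\scB_n^2$ with high probability, since the two families have about $n^{0.6}N_n$ and $n^{0.7}N_n$ rooted versions. So along this sequence $\dtv(\mC_n,\mA_n)\to1$, and $\mG_n$ is connected with probability tending to $1$.

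Finally, $\mG_n$ has an isolated vertex with probability $g_{n-1}/g_n$. Since $\cG$ has radius of convergence at least $1/10$, we have $\limsup g_{n-1}/g_n\ge1/10$. Hence the probability of being connected has lower limit at most $9/10$. \qed

\begin{thebibliography}{99}\small
\bibitem{ADJ} L. Addario-Berry, L. Devroye and S. Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees. \emph{Ann. Probab.} 41, 2013.
\bibitem{AST} N. Alon, P. Seymour and R. Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.
\bibitem{BW} E. A. Bender and N. C. Wormald. The number of rooted convex polyhedra. \emph{Canad. Math. Bull.} 31, 1988.
\bibitem{BBK} D. Blandford, G. Blelloch and I. Kash. Compact representations of separable graphs. \emph{Proc. SODA}, 2003.
\bibitem{BM} N. Broutin and J.-F. Marckert. Asymptotics of trees with a prescribed degree sequence and applications. \emph{Random Structures Algorithms} 44, 2014.
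\bibitem{CFKS} G. Chapuy, \'E. Fusy, M. Kang and B. Shoilekova. A complete grammar for decomposing a family of graphs into 3-connected components. \emph{Electron. J. Combin.} 15, 2008.
\bibitem{DFKKR} M. Drmota, \'E. Fusy, M. Kang, V. Kraus and J. Ru\'e. Asymptotic study of subcritical graph classes. \emph{SIAM J. Discrete Math.} 25, 2011.
\bibitem{GW} A. Georgakopoulos and S. Wagner. Limits of subcritical random graphs and random graphs with excluded minors. arXiv:1512.03572.
\bibitem{GN} O. Gim\'enez and M. Noy. Asymptotic enumeration and limit laws of planar graphs. \emph{J. Amer. Math. Soc.} 22, 2009.
\bibitem{KSW} M. Kang, Z. Salvy and R. Wdowinski. Block-weighted random graphs: planar and beyond. arXiv:2602.23912.
\bibitem{KR} I. Kortchemski and L. Richier. The boundary of random planar maps via looptrees. \emph{Ann. Fac. Sci. Toulouse Math.} 29, 2020.
\bibitem{McD} C. McDiarmid. Random graphs from a minor-closed class. \emph{Combin. Probab. Comput.} 18, 2009.
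\bibitem{MSW} C. McDiarmid, A. Steger and D. Welsh. Random planar graphs. \emph{J. Combin. Theory Ser. B} 93, 2005.
\bibitem{MS} R. C. Mullin and P. J. Schellenberg. The enumeration of c-nets via quadrangulations. \emph{J. Combin. Theory} 4, 1968.
\bibitem{S18} B. Stufler. Random enriched trees with applications to random graphs. \emph{Electron. J. Combin.} 25(3), 2018.
\bibitem{S18b} B. Stufler. Gibbs partitions: the convergent case. \emph{Random Structures Algorithms} 53, 2018.
\bibitem{S21} B. Stufler. Asymptotic properties of random unlabelled block-weighted graphs. \emph{Electron. J. Combin.} 28(4), 2021. We refer to the 2017 preprint, arXiv:1712.01301.
\bibitem{S23} B. Stufler. Local convergence of random planar graphs. \emph{J. Eur. Math. Soc.} 25, 2023.
\bibitem{S25} B. Stufler. Probabilistic enumeration and equivalence of nonisomorphic trees. \emph{Discrete Math. Theor. Comput. Sci.} 27(3), 2025.
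\bibitem{S26} B. Stufler. Asymptotic enumeration of unlabelled cubic planar graphs. arXiv:2606.17992.
\end{thebibliography}

\end{document}
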